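\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\var}{\mathbf{Var}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H^{d-1}}
\newcommand{\co}{\mathsf c}
\newcommand{\dd}{\mathrm d}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\begin{center}
{\large\bf FLUCTUATIONS OF EUCLIDEAN BIPARTITE MATCHING\\
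IN DIMENSIONS THREE AND FOUR}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent{\bf Abstract}: We determine the limit law and the asymptotic
variance of the minimal cost of matching two independent uniform samples on the
flat torus of dimension three or four, for the cost $|x-y|^p$ and every
$p\ge1$. The limit is a weighted chi-square series in dimension three and is
Gaussian in dimension four. It depends on $p$ only through one constant, the
effective conductivity of a random network. The proof identifies the
first-order random differences of the cost, and deduces that its Hoeffding
decomposition is dominated by the term of order two. We also bound all moments
of the edge lengths, in every dimension $d\ge3$.}

\section{Introduction}

\subsection{Overview}

Let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be independent uniform points of the torus
$\R^d/\Z^d$, whose distance is written $|x-y|$, and fix $p\ge1$. The
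\emph{random Euclidean bipartite matching problem} concerns the variable
\[
M_n=\min_{\pi}\sum_{i=1}^n|X_i-Y_{\pi(i)}|^p ,
\]
where $\pi$ runs over all permutations. For $p=1$ this is the length of the
shortest matching, and $M_n/n$ is the Kantorovich distance between the two
empirical measures. The mean has been studied extensively since \cite{AKT}; for
$d\ge3$ its order is $n^{1-p/d}$ (see \cite{GT}). Our subject is the law of
$M_n-\E M_n$.

The general central limit theorems for transport costs \cite{dBL,survey}
degenerate when the two samples have the same distribution. For $p=2$, the
linearisation proposed in \cite{CLPS} suggests comparing the cost with a
negative Sobolev norm. Ledoux \cite{Led} obtained fluctuation results in this
way for smoothed empirical measures. The fluctuations of the quadratic matching
cost on the torus were recently found by Feng and Mordant \cite{FM} in
dimensions two to four, and by Feng \cite{F5} in higher dimensions.

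The exponent $2$ is special, because the displacement is then a linear function
of the gradient of the Kantorovich potential. For $p\neq2$ the relation is
nonlinear, and for $d\ge3$ the gradient is dominated by its oscillations at the
scale of single points, so the equation cannot be linearised directly.
Concentration and variance bounds are available \cite{DMT,Fvar}. To our
knowledge, no limit law was known in dimension three or four for any $p\ne2$.

Our main result, Theorem \ref{t:main}, solves this problem for all $p\ge1$.
There is a constant $\kappa=\kappa(d,p)\in(0,\infty)$ such that, in
distribution,
\begin{align*}
n^{(p-2)/3}(M_n-\E M_n)&\longrightarrow
\frac1\kappa\sum_{k\in\Z^3\setminus\{0\}}\frac{N_k^2-1}{4\pi^2|k|^2}&&(d=3),\\
\frac{n^{(p-2)/4}}{\sqrt{\log n}}(M_n-\E M_n)&\longrightarrow
\frac{N_0}{4\pi\kappa}&&(d=4),
\end{align*}
where the $N_k$ are independent standard Gaussian variables. The variances
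converge as well. In particular, the length of the shortest matching in
dimension three has non-Gaussian fluctuations of order $n^{1/3}$.

In the work of Lachi\`eze-Rey and Peccati \cite{LRP}, which builds
on \cite{Cha}, both the Hoeffding decomposition of a functional and its
Kolmogorov distance to the normal law are read off from random difference
operators. We use the same operators, and apply their Kolmogorov bound to a
quadratic statistic in dimension four. Here the first difference of the cost has exactly the law of a
semi-discrete transport potential with exponential masses. Its derivative in a
mass is the Green function of a random electrical network, and we prove that
this Green function homogenises.

This requires control of long edges, which is a second contribution of the
paper. Corollary \ref{c:edges} shows that the rescaled edge lengths have
bounded moments of all orders, for every $d\ge3$ and $p\ge1$. This is the torus
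version of a conjecture that D'Achille, Mattesini and Trevisan
\cite[Conjecture 1.1]{DMT} state on the cube.

\subsection{Plan}

Section 2 collects the tools based on difference operators. Section 3 computes
the first difference of the cost. Section 4 contains the estimates on
potentials and edges, and Section 5 the homogenisation. The limit theorem is
proved in Section 6.

From now on we put $L=n^{1/d}$, work on the torus $\T=\R^d/L\Z^d$ of volume
$n$, and write $F=L^pM_n$ for the cost there. Functions on $\T$ are also viewed
as periodic functions, and $\br{x}=1+|x|$. We assume that $d\ge3$ and that $n$
is large. Constants $c,C>0$ depend on $d$ and $p$, and $\Lambda$ denotes a
quantity $(\log n)^C$; all three may change from line to line. An event is
\emph{negligible} if its probability is at most $C\exp(-c\log^3n)$.

\section{Difference operators}

\subsection{Decompositions and variance bounds}

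Let $Z=(Z_1,\dots,Z_N)$ have independent coordinates, and let $Z'$ be an
independent copy. Write $Z^A$ for the vector in which $Z_j$ is replaced by
$Z_j'$ for all $j\in A$. For $f(Z)\in L^2$ and $j\notin A$, set
\[
\Delta_jf(Z^A)=f(Z^A)-f(Z^{A\cup\{j\}}),\qquad
D_jf=\E[\Delta_jf(Z)\mid Z].
\]
The orthogonal Hoeffding components $f_A$ of $f$ are, up to sign, conditional
expectations of iterated differences \cite[Theorem 2.2]{LRP}, and
$D_jf=\sum_{A\ni j}f_A$. This yields the Efron--Stein inequality
\begin{equation}\label{e:ES}
\var f\le\sum_j\E(D_jf)^2 .
\end{equation}
We need a differential form of \eqref{e:ES} for points carrying exponential
masses. It is a variant of the Poincar\'e inequality for the exponential law
(compare \cite{BL}).

\begin{lemma}\label{l:hardy}
Let $Z_j=(U_j,\tau_j)$, with $\tau_j$ standard exponential and independent of
$U_j$. Suppose that $f\in L^2$ is locally Lipschitz in $\tau\in(0,\infty)^N$
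and has, as $\tau_j\downarrow0$, a limit not depending on $U_j$. Then, for
$0<a<1$ and $\vartheta_a(t)=t^a(1+t)^{1-a}$,
\[
\var f\le\frac1{1-a}\,\E\sum_j\vartheta_a(\tau_j)(\partial_{\tau_j}f)^2 .
\]
\end{lemma}

\begin{proof}
The limit does not depend on $Z_j$, so
$\E(D_jf)^2\le\E(f-f|_{\tau_j=0})^2$. In the variable $\tau_j$,
Cauchy--Schwarz gives
$(f(\tau)-f(0))^2\le\frac{\tau^{1-a}}{1-a}\int_0^\tau t^af'(t)^2dt$. It remains
to use $\E[\tau^{1-a};\tau>t]\le e^{-t}(1+t)^{1-a}$.
\end{proof}

\subsection{A quadratic statistic}

Put $\nu_A^{-1}=\binom N{|A|}(N-|A|)$, so that $\sum_{A\not\ni j}\nu_A=1$, and
let
\[
T=\frac12\sum_j\sum_{A\not\ni j}\nu_A\,\Delta_jf(Z)\,\Delta_jf(Z^A).
\]
Define $T'$ in the same way, with the last factor replaced by its absolute
value.

\begin{theorem}[See {\cite[Theorem 4.2]{LRP}}]\label{t:LRP}
If $f(Z)$ is centred with variance $\sigma^2\in(0,\infty)$, the Kolmogorov
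distance satisfies
\[
d_K(f/\sigma,N_0)\le\sigma^{-2}\big(\sqrt{\var T}+\sqrt{\var T'}\big)
+\sigma^{-3}\sum_j\|\Delta_jf(Z)\|_6^3 .
\]
\end{theorem}

Fix a smooth radial probability density $\eta$ supported in the unit ball. Let
$\Gamma$ be the mean-zero solution of $-\Delta\Gamma=\eta-1/n$ on $\T$, and let
$\Gamma_x=\Gamma(\cdot-x)$. The standard Green function estimates read
\begin{equation}\label{e:green}
|\nabla^j\Gamma(x)|\le C\br{x}^{2-d-j},\qquad j=0,1,2 .
\end{equation}
Set $s_n=\int_\T\br{x}^{4-2d}dx$. This is of order $L$ if $d=3$, and of order
$\log n$ if $d=4$. Take $Z=(X_1,\dots,X_n,Y_1,\dots,Y_n)$, with signs
$\epsilon_i=1$ for $i\le n$ and $\epsilon_i=-1$ otherwise, and define
\[
U=\sum_{i<j}\epsilon_i\epsilon_j\Gamma(Z_i-Z_j).
\]

\begin{proposition}\label{p:U}
If $d=3$, then $L^{-2}U$ converges in law to
$\sum_{k\ne0}(N_k^2-1)/(4\pi^2|k|^2)$, and the variances converge. If $d=4$,
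then $\var U\sim n\log n/(16\pi^2)$ and
$d_K(U/\sqrt{\var U},N_0)\le C/\sqrt{\log n}$.
\end{proposition}

\begin{proof}
Let $(\varphi_k)$ be the real trigonometric basis, orthonormal for the uniform
law. Then
\[
U=L^2\sum_{k\ne0}\frac{\hat\eta(k/L)}{4\pi^2|k|^2}\,Q_k,\qquad
Q_k=\frac1{2n}\sum_{i\ne j}\epsilon_i\epsilon_j\varphi_k(Z_i)\varphi_k(Z_j).
\]
The $Q_k$ are orthogonal, have variance $2-1/n$, and converge jointly to the
variables $N_k^2-1$. This proves the claims for $d=3$, where
$\sum|k|^{-4}<\infty$. It also gives the variance for $d=4$, where
$\sum\hat\eta(k/L)^2|k|^{-4}\sim2\pi^2\log L$.

Let $d=4$. Rosenthal's inequality gives $\|\Delta_jU(Z^A)\|_6\le C\sqrt{s_n}$.
Write $T$, or $T'$, as $\sum_jt_j$, and resample the pair $(Z_l,Z_l')$. Then
$t_l$ changes by $O(s_n)$ in $L^2$. For $j\ne l$, $t_j$ changes by at most
$b_jh_j$, where $\|h_j\|_6\le C\sqrt{s_n}$ and $b_j$ is the sum of $|\Gamma|$
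over the eight differences between a version of $Z_j$ and a version of $Z_l$.
By \eqref{e:green}, $\|\sum_jb_j^{3/2}\|_2\le CL$, and therefore
\[
\Big\|\sum_jb_jh_j\Big\|_2\le\Big\|\sum_jb_j^{3/2}\Big\|_2^{2/3}
\Big\|\sum_jh_j^3\Big\|_2^{1/3}\le C\sqrt{ns_n}.
\]
Now \eqref{e:ES} gives $\var T+\var T'\le Cn^2s_n$, and Theorem \ref{t:LRP}
applies.
\end{proof}

\section{Laguerre networks and the first difference of the cost}

\subsection{Cells and conductances}

Consider finitely many \emph{nuclei} $y\in\T$, with weights $w_y\in\R$, and put
\[
\Psi_w(x)=\min_y\big(|x-y|^p-w_y\big).
\]
The \emph{cell} $V_y$ is the set where $y$ attains the minimum, and $m_y(w)$ is
its volume. The \emph{facet} $S_{yy'}=V_y\cap V_{y'}$ lies in a level set of
$g(x)=g_{yy'}(x)=|x-y|^p-|x-y'|^p$. Define conductances, a Laplacian and an
energy by
\[
\co_{yy'}=\int_{S_{yy'}}\frac{d\cH}{|\nabla g|},\quad
(\cL f)_y=\sum_{y'}\co_{yy'}(f_y-f_{y'}),\quad
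\cD(f)=\sum_{\{y,y'\}}\co_{yy'}(f_y-f_{y'})^2 .
\]
We use the same notions in $\R^d$, and with cells restricted to a box. This
network is the usual Hessian of semi-discrete transport \cite{KMT}; see
\cite{F5} for a related use of a random walk when $p=2$.

In $\R^d$, let $\delta=|y-y'|$, $r=|x-y|$, $r'=|x-y'|$, and let $\rho$ be the
distance from $x$ to the line $yy'$. After integration over rotations about
this line, the volume element is $C\delta^{-1}rr'\rho^{d-3}dr\,dr'$. On a level
set of $g$ we may assume by symmetry that $r'\ge\max(r,\delta/2)$. The integral
of $|\nabla g|^{-1}$ over its part $\{r,r'\le D\}$ is then at most
$C\delta^{-1}\int (r')^{d-p}dr\le CD^d\delta^{-p}$. On $\T$ one adds up
boundedly many lifts. Hence
\begin{equation}\label{e:upper}
\co_{yy'}\le CD^d|y-y'|^{-p}\quad
\text{if $S_{yy'}$ is within distance $D$ of both nuclei.}
\end{equation}
By the coarea formula, $w\mapsto m(w)$ is thus Lipschitz, with derivative $\cL$
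almost everywhere. By Fubini's theorem, for almost every $w$ the intersections
of three cells are $\cH$-null. We assume this property in the next lemma.

A function $f$ of the nuclei is identified with the function equal to $f_y$ on
$V_y$. For a set $O$, let
\[
\cN_O(f)=\int_O\int_{|z|\le1}|f(x+z)-f(x)|^2dz\,dx,\qquad\cN=\cN_\T .
\]
Let $f_B$ be the mean of $f$ on a cube $B$ of side $R\ge1$. Cutting segments
into steps of length at most one gives
\begin{equation}\label{e:poinc}
\int_B|f-f_B|^2\le CR^2\cN_B(f).
\end{equation}

\begin{lemma}\label{l:ell}
Suppose that, in the $4$-neighbourhood of $O$, every point is within distance
$D\ge1$ of its nucleus and every unit ball contains at most $N$ nuclei. Put
$A=C(D^{p-1}+N)$, and let $\cD_O$ be the part of $\cD$ coming from facets
within distance one of $O$. Then
\[
\cN_O(f)\le A\,\cD_O(f),\qquad
\sum_{\{y,y'\}}\int_{S_{yy'}\cap B(x,1)}|\nabla g|\,d\cH\le A\quad(x\in O).
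\]
\end{lemma}

\begin{proof}
Almost every segment near $O$, of length at most $2$ and direction $e$, crosses
finitely many facets, transversally. Along it $\partial_e\Psi_w$ is bounded by
$pD^{p-1}$, has no upward jumps, and drops by $|\partial_eg|$ at each crossing.
Inside $V_y$ it grows at rate at most $C|x-y|^{p-2}$, which is at most
$CD^{p-1}$ when $|x-y|\ge1$. By convexity, a nucleus within distance one of the
segment contributes at most $C$ to the total growth. Thus
$\sum|\partial_eg|\le C(D^{p-1}+N)$, the sum being over crossings. Integration
over segments parallel to the axes gives the second claim.

For $z=|z|e$, Cauchy--Schwarz now yields
\[
|f(x+z)-f(x)|^2\le C(D^{p-1}+N)\sum_{\rm crossings}
\frac{(f_y-f_{y'})^2}{|\partial_eg|}.
\]
The points $x$ whose segment crosses a surface element $d\cH$ have measure
$|z|\,|\partial_eg|\,|\nabla g|^{-1}d\cH$. Integrating gives the first claim.
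\end{proof}

Along a segment of weights $w+sv$, $0\le s\le1$, the derivative of
$\Psi_{w+sv}$ equals $-v_y$ on the current cell of $y$. If Lemma \ref{l:ell}
applies with the same $A$ for all $s$, we obtain
\begin{equation}\label{e:path}
m(w+v)-m(w)=\int_0^1\cL^sv\,ds,\qquad
\cN_O(\Psi_w-\Psi_{w+v})\le A\int_0^1\cD_O^s(v)\,ds .
\end{equation}
These formulas hold for almost every translate of the segment. The inequalities
that we derive from them extend to all segments by continuity. In particular,
\begin{equation}\label{e:mono}
\cN(\Psi_w-\Psi_{w+v})\le A\sum_yv_y\big(m_y(w+v)-m_y(w)\big).
\end{equation}
With at most $2n$ nuclei, one may always take $A=n^C$.

Let $\beta$ be a finitely supported measure of mass $n$. Kantorovich duality
provides weights with $m_y(w)=\beta(\{y\})$. We write $\Psi_\beta$ for
$\Psi_w$, normalised to have mean zero. The formula
\begin{equation}\label{e:ctr}
w_y=\min_z\big(|z|^p-\Psi_\beta(y+z)\big)
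\end{equation}
recovers the weights and extends them to all of $\T$, with the same modulus of
continuity as $\Psi_\beta$. Further nuclei with these weights receive null
cells. So \eqref{e:mono} shows that $\Psi_\beta$ is unique and depends
continuously on the masses, including when one of them vanishes. Where all
masses are positive, Lemma \ref{l:ell} makes $\cL$ locally uniformly positive
modulo constants, so the weights are locally Lipschitz functions of the masses.
Almost everywhere, variations are related by
\begin{equation}\label{e:der}
\dot m=\cL\dot w,\qquad \dot\Psi_\beta=-\dot w .
\end{equation}

\subsection{An exact representation}

Level sets of $g$ are null, so the optimal permutation $\pi$ is almost surely
unique. Let $C_b$ be the minimal cost of matching $X_1,\dots,X_{n-1}$ with the
points $Y_{b'}$, $b'\ne b$, and give $Y_b$ the weight $w_b=-C_b$. Then
$F=\Psi_w(X_n)$, and $X_n$ is matched with the nucleus of its cell. With
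$\beta=\sum_bm_b(w)\delta_{Y_b}$ and $\Psi=\Psi_\beta$, we get
\begin{equation}\label{e:DF}
D_nF=\Psi(X_n),\qquad\text{where $X_n$ is independent of $\beta$.}
\end{equation}

The next proof uses a change of variables along a tree of tight constraints.
Mordant \cite{Mor} uses this device for independent costs. Spanning trees in
the assignment problem are also studied in \cite{CSS}.

\begin{proposition}\label{p:dir}
Given $Y$, the vector $(m_b/n)_{b\le n}$ is uniform on the simplex.
Equivalently, $\beta$ has the law of $(n/\Sigma)\sum_b\tau_b\delta_{Y_b}$,
where the $\tau_b$ are independent standard exponential variables, independent
of $Y$, and $\Sigma=\sum_b\tau_b$.
\end{proposition}

\begin{proof}
Give each $X_i$, $i<n$, mass $n$, and each $Y_b$ mass $n-1$. An extreme optimal
transport plan is supported by a forest, which is connected because $n$ and
$n-1$ are coprime. It has $2n-2$ edges, and every $X_i$ has degree at least
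two, hence exactly two. Duality therefore gives weights $w'$ and a spanning
tree $(e_1,\dots,e_{n-1})$ of the nuclei with $X_i\in S_{e_i}(w')$ for all $i$.

For any such weights and tree, root the tree at $b$ and match $X_i$ with the
end of $e_i$ farther from $b$. This matching is optimal by duality, so
$C_b=\sum_i\Psi_{w'}(X_i)+\sum_{b'\ne b}w'_{b'}$. Thus $w'=w$ up to a constant,
which we fix by setting $w_n=0$.

For a fixed labelled tree, the map from $w$ to its differences $g_{e_i}(X_i)$
along the edges has determinant $\pm1$. By the coarea formula in each $X_i$,
the probability that this tree is admissible and that $w\in dw$ is
$n^{1-n}\prod_i\co_{e_i}(w)\,dw$. The same computation shows that almost surely
no $X_i$ lies in three cells, so the tree is unique. By the matrix-tree
theorem, $w$ has density
\[
n^{1-n}(n-1)!\,\det(\partial m_b/\partial w_{b'})_{b,b'<n}.
\]
This vanishes almost everywhere on the set where some $m_b=0$, and
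$w\mapsto m$ is injective off that set. By the area formula, $m$ has density
$n^{1-n}(n-1)!$ on its range. This number is the reciprocal of the volume of
the whole simplex.
\end{proof}

In Sections 4 and 5 we realise $\beta$ through the variables $(Y_b,\tau_b)$.

\section{Bounds on potentials and edges}

\subsection{The longest edge}

Let $D(\beta)$ be the largest distance from a nucleus to a point of its cell.
Then $\Psi$ is $pD(\beta)^{p-1}$-Lipschitz. Conversely, $\Psi(y)\le-w_y$ gives
\begin{equation}\label{e:long}
|x-y|^p\le\Psi(x)-\Psi(y),\qquad x\in V_y .
\end{equation}

\begin{proposition}\label{p:sup}
Outside a negligible event, $D(\beta)\le\Lambda$ and
$|\Psi(x+z)-\Psi(x)|\le\Lambda\br{z}^{9/10}$ for all $x$ and $z$.
\end{proposition}

\begin{proof}
Let $N_B$ be the number of nuclei in $B$. By Bernstein's inequality and a
discretisation, outside a negligible event we have $|\Sigma-n|\le\Lambda\sqrt
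n$ and
\begin{equation}\label{e:reg}
|N_B-R^d|+|\beta(B)-R^d|\le\Lambda R^{d/2}
\quad\text{for all cubes $B$ of side $R\in[1,L]$.}
\end{equation}
Fix $D\le\sqrt dL$ exceeding a sufficiently large power of $\log n$, and put
$S=D^{p-1}$. In this proof an event is called \emph{exceptional} if its
probability is bounded by a quantity of the form
\[
\eps_D=n^C\big(\P(D(\beta)>D)+e^{-c\log^3n}\big).
\]
We shall show that $\{D(\beta)>D/2\}$ is exceptional. Tile $\T$ by cubes $B$ of
side $R$, where $R\ge D$ or $R=L$.

\smallskip
\emph{Step 1: resampling inside the cubes.} Given all the $N_B$ and $\beta(B)$,
the measure $\beta$ has the same law as
\begin{equation}\label{e:star}
\beta^*=\sum_B\frac{\beta(B)}{\Sigma_B}\sum_{i\le N_B}
\tau_{B,i}\,\delta_{U_{B,i}},\qquad\Sigma_B=\sum_{i\le N_B}\tau_{B,i},
\end{equation}
with fresh exponential variables $\tau_{B,i}$ and uniform points
$U_{B,i}\in B$. We claim that, outside an exceptional event,
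\begin{equation}\label{e:res}
\|\Psi_\beta-\Psi_{\beta^*}\|_\infty\le\Lambda SR^{2/3}.
\end{equation}

Condition on counts and masses satisfying \eqref{e:reg}. Let $\zeta$ be the
uniform density on a cube of side $\rho=R^{2/3}$, and let
$\Phi=\int\zeta\Psi_{\beta^*}$. In the network of $\beta^*$, solve
$(\cL f)_y=\int_{V_y}(\zeta-1/n)$. By \eqref{e:der},
\[
\partial_{\tau_{B,i}}\Phi=-\frac{\beta(B)}{\Sigma_B}
\big(f_{U_{B,i}}-\tilde f_B\big),
\]
where $\tilde f_B$ is the $\beta^*$-mean of $f$ over the nuclei in $B$.
Applying \eqref{e:poinc} along cubes of doubling sides, and using $d\ge3$, we
get $\cD(f)=\int(\zeta-1/n)f\le C\rho^{1-d/2}\cN(f)^{1/2}$. Lemma \ref{l:ell}
then gives $\cN(f)\le CA^2/\rho$.

Take $a=1-1/\log^3n$, and let
$W=(1-a)^{-1}\sum\vartheta_a(\tau_{B,i})(\partial_{\tau_{B,i}}\Phi)^2$. Outside
a negligible event, $\beta^*$ satisfies \eqref{e:reg}, all
$\Sigma_B\ge R^d/2$, and all $\tau_{B,i}\ge e^{-\log^3n}$. The last bound gives
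$\vartheta_a(\tau_{B,i})\le C\tau_{B,i}$. If also $D(\beta^*)\le D$, then
$A\le\Lambda S$, and the cells of the nuclei in $B$ lie in the tripled cube
$3B$. Hence
\[
W\le\Lambda\sum_B\int_{3B}|f-f_{3B}|^2\le\Lambda R^2\cN(f)
\le\Lambda S^2R^{4/3}=:\sigma^2 .
\]
In all cases
$W\le n^C\max_B\Sigma_B^{-1}\max_{B,i}(1+1/\tau_{B,i})^{1-a}$. This is at most
$n^C$ in $L^2$, and at most $n^C$ pointwise outside the negligible event.
Therefore $\E[W;W>\sigma^2]\le\eps_D$.

Let $\mu$ be a conditional median of $\Phi$, and let
$q_j=\P(\Phi>\mu+2j\sigma)$. Apply Lemma \ref{l:hardy} conditionally to
$\min\{1,(\Phi-\mu-2j\sigma)_+/(2\sigma)\}$. This variable vanishes with
conditional probability at least $1/2$, so its second moment is at most twice
its variance. We obtain $q_{j+1}\le q_j/2+\eps_D$, and the lower tail is
treated in the same way. After $\lceil\log^3n\rceil$ steps,
$|\Phi-\mu|\le\Lambda\sigma$ outside an exceptional event. The same holds for
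$\int\zeta\Psi_\beta$. A union bound over a unit net of centres, together with
the Lipschitz bound, proves \eqref{e:res}.

\smallskip
\emph{Step 2: a maximum principle.} Let $\beta_1,\beta_2$ satisfy
\eqref{e:reg}, $D(\beta_i)\le D$, and $|\beta_1-\beta_2|(B)\le\Lambda R^{d/2}$
for all cubes of the tiling. We claim that $H=\Psi_{\beta_1}-\Psi_{\beta_2}$
satisfies
\begin{equation}\label{e:max}
\max H\le\max_B\min_BH+\Lambda SR^{9/10}.
\end{equation}
The argument is a level-set iteration in the manner of De Giorgi.

Define $w^1,w^2$ by \eqref{e:ctr} on the union of the supports. Put
$v=w^2-w^1$ and $\bar w=w^1+(v-t)_+=\max(w^1,w^2-t)$. Then
$(H-t)_+=\Psi_{w^1}-\Psi_{\bar w}$, and $m_y(\bar w)\le m_y(w^2)$ whenever
$v_y>t$. All weights between $w^1$ and $\bar w$ are $pS$-Lipschitz. Comparison
with a nucleus within distance $D$ shows that their cells satisfy
$|x-y|^p\le D^p+pS(|x-y|+D)$. If $p>1$, this gives $|x-y|\le CD$. If $p=1$, the
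constant $A$ does not involve this distance. In both cases \eqref{e:mono}
yields
\[
\cN((H-t)_+)\le\Lambda S\sum_y(v_y-t)_+\,|\beta_1-\beta_2|(\{y\}).
\]

The minimum defining $w^1_y$ is attained at some $|z|\le CD$ (at $z=0$ if
$p=1$), and then $v_y\le H(y+z)$. Let $K(t)$ count the cubes with $\max_BH>t$.
Fix $h>0$ and suppose that $t\ge\max_B\min_BH+Sh$. Then $H-t\le CSR$
everywhere, so
\[
\cN((H-t)_+)\le\Lambda S^2R^{d/2+1}K(t).
\]
In a cube counted by $K(t+Sh)$, the Lipschitz bound shows that $(H-t)_+$
vanishes on a set of volume $ch^d$, and exceeds $Sh/2$ on another such set.
By \eqref{e:poinc},
\[
K(t+Sh)\le\Lambda R^{d/2+3}h^{-d-2}K(t).
\]
Since $d/2+3\le\frac9{10}(d+2)$, the factor is at most $1/2$ for a suitable
$h=\Lambda R^{9/10}$. After $O(\log n)$ steps $K$ vanishes, which proves
\eqref{e:max}.

\smallskip
\emph{Step 3: comparison with a translate.} Fix $z\in\Z^d$ with $|z|\le dL$,
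and let $\beta'$ be the translate of $\beta$ with potential $\Psi(\cdot+z)$.
Build $\beta^*$ and $\beta'^*$ by \eqref{e:star}, using the \emph{same} fresh
variables. Outside a negligible event, their counts in each cube differ by at
most $\Lambda R^{d/2}$ and their normalising factors are
$1+O(\Lambda R^{-d/2})$. Hence $|\beta^*-\beta'^*|(B)\le\Lambda R^{d/2}$.

Let $\Omega(z)=\max_x(\Psi(x+z)-\Psi(x))$. Steps 1 and 2 show that, outside an
exceptional event,
\[
\Omega(z)\le\max_B\min_{x\in B}\big(\Psi(x+z)-\Psi(x)\big)+\Lambda SR^{9/10}.
\]
If $4(D+|z|)>L$, take $R=L$; the minimum is then nonpositive. Otherwise take
$R$ between $4(D+|z|)$ and $8(D+|z|)$. Each cube then contains two points $x$
and $x+z$, so the minimum is at most $\Omega(2z)/2$. A union bound over $z$ and
iteration give, outside an exceptional event,
\begin{equation}\label{e:holder}
\Omega(z)\le\Lambda S\sum_{j\ge0}2^{-j}(D+2^j|z|)^{9/10}
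\le\Lambda S(D+|z|)^{9/10}.
\end{equation}
The Lipschitz bound extends this to all $z\in\R^d$.

By \eqref{e:long}, $D(\beta)^p\le\Lambda D^{p-1/10}$. This forces
$D(\beta)\le D/2$ once $D$ exceeds a fixed power of $\log n$. Thus
$\P(D(\beta)>D/2)\le\eps_D$. Start from $D=\sqrt dL$, for which
$\P(D(\beta)>D)=0$, and halve $D$ repeatedly. The accumulated factor is only
$\exp(C\log^2n)$, so $\{D(\beta)>\Lambda\}$ is negligible. Finally, use
\eqref{e:holder} with $D=\Lambda$.
\end{proof}

\subsection{The local limit}

We now remove the logarithms by comparing tori of different sizes. Let
$\mathcal Y$ be a Poisson process of unit intensity in $\R^d$, with independent
standard exponential marks $\tau_y$.

\begin{proposition}\label{p:loc}
\begin{itemize}
\item[\rm(i)] The models can be coupled with $\mathcal Y$ so that, on bounded
sets, the marked nuclei agree with $\mathcal Y$ with probability tending to
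one, and $\Psi-\Psi(0)$ converges uniformly in probability. The limit
$\Psi^\infty$ is a function of $\mathcal Y$.
\item[\rm(ii)] For every $q$, and uniformly in $n\le\infty$, one has
$\P(\osc_{B(0,t)}\Psi>t^{19/20})\le C_qt^{-q}$.
\end{itemize}
\end{proposition}

\begin{proof}
For each $n$, independently, take a uniformly shifted grid in $\R^d$ of mesh
$R=L^{1/4}$. Attach to each of its cubes a marked sample on $\T$ which has the
correct law and agrees with $\mathcal Y$ in that cube, except with probability
$n^{-1/2}$. This is possible by Poisson approximation. We use the same rule in
every cube, with independent auxiliary randomness. Let $\Psi^{(n)}$ be the
potential attached to the cube containing the origin; it has the law of $\Psi$.

Let $n\le n'\le2n$, and let $O$ be the intersection of a cube from each grid.
Suppose that both samples agree with $\mathcal Y$ in $O$, and satisfy
Proposition \ref{p:sup}, \eqref{e:reg} and the bound on $\Sigma$. Let $H$ be
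the difference of their potentials, and $v=w'-w$ the difference of their
weights in $O$. After subtracting a constant, $|v|\le\Lambda R^{9/10}$. Let
$O^-$ consist of the points of $O$ farther than a suitable $\Lambda$ from
$\partial O$. We claim that
\begin{equation}\label{e:cacc}
\cN_{O^-}(H)\le\Lambda R^{9/10}\big(\cH(\partial O)+n^{-1/2}|O|\big).
\end{equation}

We may assume $O^-\ne\emptyset$. Consider the cells in $O$ of the nuclei in
$O$, with weights $w+sv$. These weights obey the increment bound of Proposition
\ref{p:sup}, so every point of $O$ is within $\Lambda$ of its nucleus. Let $I$
be the set of nuclei at distance more than a sufficiently large $\Lambda$ from
$\partial O$. Their cells at $s=0,1$ are those of the two samples. By
\eqref{e:path},
\[
\int_0^1\sum_{\{y,y'\}\subset I}\co^s_{yy'}(v_y-v_{y'})^2ds
=\sum_{y\in I}v_y(m'_y-m_y)
-\sum_{y\in I,\,y'\notin I}v_y\int_0^1\co^s_{yy'}(v_y-v_{y'})\,ds .
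\]
We have $\sum_I|m'_y-m_y|\le\Lambda n^{-1/2}|O|$. The last sum has at most
$\Lambda\cH(\partial O)$ nonzero terms. The level of $g$ defining a facet moves
at speed $v_y-v_{y'}$, so the coarea formula bounds each of the integrals there
by the volume of a ball of radius $\Lambda$. The second part of \eqref{e:path}
now gives \eqref{e:cacc}.

For the box $O$ containing the origin, $\E[\cH(\partial O)/|O|]\le C/R$. Also
$[-r,r]^d\subset O^-$ except with probability $C(r+\Lambda)/R$. By stationarity
of the construction and \eqref{e:cacc}, the expectation of $\cN_{[-r,r]^d}(H)$
on the event that all these conditions hold is at most $\Lambda r^dR^{-1/10}$.
Since $H$ is $\Lambda$-Lipschitz, \eqref{e:poinc} gives
$(\osc_{[-r,r]^d}H)^{d+2}\le\Lambda r^2\cN_{[-r,r]^d}(H)$. Markov's inequality
yields, for some $c>0$,
\begin{equation}\label{e:cauchy}
\P\Big(\osc_{B(0,n^c)}(\Psi^{(n)}-\Psi^{(n')})>Cn^{-c}\Big)\le Cn^{-c}.
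\end{equation}
Repeated doubling extends this to all $n'\ge n$, which proves the convergence.
Given $\mathcal Y$, the $\Psi^{(n)}$ are independent, so their limit is a
function of $\mathcal Y$.

For (ii), let $t$ be large, and put $n_0=\lceil\exp(t^{c'})\rceil$. Choose $c'$
so small that $\Lambda\le t^{1/30}$ for $n\le n_0$. If $n\le n_0$, the event in
(ii) is negligible by Proposition \ref{p:sup}. It is also empty unless
$n\ge t^c$, because $\osc\Psi\le CL^p$. If $n>n_0$, compare with $n_0$ using
\eqref{e:cauchy}.
\end{proof}

By exchangeability, \eqref{e:long} and the last two propositions, we obtain the
following.

\begin{corollary}\label{c:edges}
Let $d\ge3$ and $p\ge1$. On the unit torus, the optimal matching satisfies
\[
\E\sum_i|X_i-Y_{\pi(i)}|^q\le C_qn^{1-q/d}\qquad\text{for every }q>0 .
\]
Outside a negligible event, its longest edge is at most $(\log n)^Cn^{-1/d}$.
\end{corollary}

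Call a random variable \emph{tame} if each of its moments is bounded uniformly
in $n\le\infty$. Let $\varrho(x)$ be the least integer such that, for all
integers $t\ge\varrho(x)$, the ball $B(x,t)$ contains at most $t^{d+1}$ nuclei
and $\osc_{B(x,t)}\Psi\le t^{19/20}$. This variable is tame. By \eqref{e:long},
a power of $C\varrho(x)$ bounds the number and the radii of the cells near $x$
and of their neighbours. It also bounds the constant $A$ of Lemma \ref{l:ell}
for a cube containing them.

It follows that the weights and the cells converge locally, and that the
limiting cells have volumes $\tau_y>0$. The limiting network is locally finite.
It is jointly stationary with $\mathcal Y$ and a function of it, hence ergodic.

Integrals of continuous functions over facets, and the conductances, converge
too. To see this, note first that $\nabla g\ne0$ on the limiting level
surfaces. For $p>1$ it never vanishes, and for $p=1$ positivity of the volumes
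gives $|w_y-w_{y'}|<|y-y'|$. Next, level surfaces of $g_{yy'}$ and $g_{yy''}$
can be tangent at $x$ only if $x-y$, $x-y'$ and $x-y''$ are linearly dependent.
The three nuclei are not collinear, so $x$ then lies in their plane, which
meets the surfaces in curves. Triple intersections are therefore $\cH$-null.
The implicit function theorem and dominated convergence give the claim.

\section{Homogenisation}

\subsection{The effective conductivity}

An \emph{edge} is a pair of nuclei with $\co_{yy'}>0$. A \emph{field} is an
antisymmetric function on edges, and
$\br{a,a'}=\sum_{\{y,y'\}}\co_{yy'}a_{yy'}a'_{yy'}$, with norm $\|\cdot\|$.
Put $(\dd f)_{yy'}=f_{y'}-f_y$. A field is \emph{divergence-free} if it is
orthogonal to $\dd f$ for every finitely supported $f$. A smooth vector field
$W$ defines the field
\[
[W]_{yy'}=\frac1{\co_{yy'}}\int_{S_{yy'}}W\cdot\mathbf n\,d\cH,
\]
where the normal $\mathbf n$ points from $V_y$ to $V_{y'}$. Cauchy--Schwarz
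and, on $\T$, the divergence theorem give
\begin{equation}\label{e:flux}
\co_{yy'}[W]_{yy'}^2\le\int_{S_{yy'}}|W|^2|\nabla g|\,d\cH,\qquad
\br{[W],\dd f}=-\int f\operatorname{div}W .
\end{equation}

Very close nuclei may be joined by a large conductance, so we give them a
common position. Link nuclei at distance less than $\delta_0$, where
$|B(0,\delta_0)|=1/2$. Counting paths shows that the resulting clusters have
tame diameters. Let $\xi(y)$ be the nucleus with the largest mark in the
cluster of $y$. We write $\dd\xi_i$ for the $i$th coordinate of
$\xi(y')-\xi(y)$, using a shortest representative on $\T$. By \eqref{e:upper},
edges with $\dd\xi\ne0$ have tame conductances. Together with Lemma \ref{l:ell}
and \eqref{e:flux}, this shows that $\dd\xi_i$ and $[\be_i]$ have tame energy
near any unit cube, where $(\be_i)$ is the standard basis.

On the infinite network, consider the Hilbert space of translation-equivariant
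fields with
\[
\|a\|_*^2=\frac12\,\E\sum_{y\in[0,1)^d}\sum_{y'}\co_{yy'}a_{yy'}^2<\infty .
\]
Let $\mathscr P$ be the closure of the fields $\dd\phi$ of finite norm, with
$\phi$ bounded and equivariant. Let $\mathscr S$ be the closure of the fields
$\sum_y\sigma_y$ of the following form: $y\mapsto\sigma_y$ is equivariant and,
for some deterministic $K$, each $\sigma_y$ is divergence-free, has norm at
most $K$, and is supported within distance $K$ of $y$. Define
\begin{equation}\label{e:kappa}
\kappa=\inf_{a\in\mathscr P}\|\dd\xi_1+a\|_*^2 .
\end{equation}
The next lemma adapts the classical Weyl decomposition (see \cite{JKO}) to this
network.

\begin{lemma}\label{l:weyl}
One has $0<\kappa<\infty$, and
$\kappa[\be_i]-\dd\xi_i\in\mathscr P\oplus\mathscr S$ for every $i$.
\end{lemma}

\begin{proof}
Let $a=\dd f$ be equivariant with finite norm; $f$ itself need not be
equivariant. Mass transport gives $a\perp\mathscr S$. The distributional
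gradient of the piecewise constant function $f$ is a stationary vector measure.
Its variation has finite intensity, by Cauchy--Schwarz and Lemma \ref{l:ell},
and its mean is $(\br{a,[\be_j]}_*)_j$. This mean vanishes for a stationary
integrable function. Applying this to $\phi$ and to $\xi_i-x_i$, we get
\[
\mathscr P\perp\mathscr S,\qquad[\be_j]\perp\mathscr P,\qquad
\dd\xi_i\perp\mathscr S,\qquad\br{\dd\xi_i,[\be_j]}_*=\delta_{ij}.
\]

We claim that a field $a$ orthogonal to $\mathsc{}\mathscr P$, to $\mathscr S$
and to all the $[\be_j]$ is zero. Testing against local cycles shows that
$a=\dd f$. Testing against functions $\phi$ supported on nuclei of bounded
total conductance shows that $a$ is divergence-free. The gradient of $f$ has
mean zero. By the ergodic theorem and compactness in $BV$, there are constants
$c_R$ such that, almost surely, $(f(R\,\cdot)-c_R)/R\to0$ in $L^1([-3,3]^d)$.

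Let $f^R$ be $f-c_R$ truncated at $\pm\eps R$. Let $\chi$ be a smooth cutoff,
equal to one on $[-1,1]^d$ and supported in $[-2,2]^d$, and put
$\chi_R=\chi(\xi/R)$. With a bar denoting the average over the two ends of an
edge, the identity $\br{a,\dd(\chi_Rf^R)}=0$ reads
\[
\sum\co\,\bar\chi_R\,a\,\dd f^R=-\sum\co\,\overline{f^R}\,a\,\dd\chi_R .
\]
By the ergodic theorem, the right side is at most $(C\eps\|a\|_*+o(1))R^d$. The
terms on the left are nonnegative, and $\dd f^R=a$ if neither end is truncated.

Edges with a truncated end in the inner cube carry energy $o(R^d)$. Indeed, by
the $L^1$ convergence, only $o(R^d)$ truncated nuclei there have a cell of
volume at least $1/K$ and radius at most $K$. The energy density at nuclei
which violate these bounds, or have incident energy above $K$, tends to zero as
$K\to\infty$. We conclude that $\|a\|_*^2\le C\eps\|a\|_*$ for every $\eps$,
which proves the claim.

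So $(\mathscr P\oplus\mathscr S)^\perp$ has dimension at most $d$. By the
orthogonality relations, the projections onto it of $(\dd\xi_i)$ and
$([\be_i])$ are dual bases. The Gram matrix of the first basis is positive
definite. It is invariant under the symmetries of the cube, so it equals
$\kappa$ times the identity. Hence $\dd\xi_i$ and $\kappa[\be_i]$ have the same
projection.
\end{proof}

We transfer this to $\T$. Given $R\ge1$, tile $\T$ by cubes $B$ of side
$L/\lfloor L/R\rfloor$, with centres $x_B$. The functions
$\omega_B(y,y')=\frac12(\mathbf 1_B(\xi(y))+\mathbf 1_B(\xi(y')))$ form a
partition of unity on the edges.

\begin{lemma}\label{l:cell}
For every $\eps>0$ there are $R$ and $K$ such that the following holds for
large $n$. For each $B$ and $i$, there are a function $\phi_{B,i}$ and a
divergence-free field $\sigma_{B,i}$, both supported on the nuclei with
$\xi\in B$, such that $|\phi_{B,i}|\le K$ and the field
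\[
r_{B,i}=\omega_B\big(\kappa[\be_i]-\dd\xi_i\big)+\sigma_{B,i}-\dd\phi_{B,i}
\]
satisfies $(\E\|r_{B,i}\|^{16})^{1/16}\le\eps|B|^{1/2}$.
\end{lemma}

\begin{proof}
Fix $\delta\in(0,1)$. By Lemma \ref{l:weyl}, there are a bounded $\phi$ and a
field $\sigma=\sum\sigma_y$ as above such that
$\|\kappa[\be_i]-\dd\xi_i+\sigma-\dd\phi\|_*^2<\delta^2$. For a cube $B$ of
side $R$ in $\R^d$, put $\phi_{B,i}=\phi\,\mathbf 1_B(\xi)$. Let $\sigma_{B,i}$
be the sum of those $\sigma_y$ that are supported in $\{\xi\in B\}$. Edges
leaving this set have $\dd\xi\ne0$, hence tame conductances. By stationarity
and dominated convergence, the boundary errors have expected energy $o(R^d)$.
So, for large $R$, Markov's inequality gives $\|r_{B,i}\|^2<\delta|B|$ with
probability greater than $1-\delta$.

In the coupling of Proposition \ref{p:loc}, use the same values $\phi_{B,i}$
and the same flows $\co\,\sigma_{B,i}$ on $\T$. The energy of $r_{B,i}$
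converges, because the facet integrals do. Edges absent from the limit
contribute $o(1)$, by \eqref{e:flux}. Thus, for large $n$, a choice with
$\|r_{B,i}\|^2<\delta|B|$ exists with probability at least $1-\delta$.

When it does not exist, take $\phi_{B,i}=0$ and $\sigma_{B,i}=0$. Then
$\|r_{B,i}\|^2/|B|$ is bounded by an average of tame variables, so it is tame
uniformly in $R$. H\"older's inequality gives the result for small $\delta$.
\end{proof}

\subsection{The Green function}

Write $\bar f=n^{-1}\int_\T f$. For a nucleus $y$, let $G_y$ be the mean-zero
function such that
\[
\br{\dd G_y,\dd f}=f_y-\bar f\qquad\text{for all }f .
\]
Put $\vartheta_y=\vartheta_{3/4}(\tau_y)$.

\begin{proposition}\label{p:green}
If $d\in\{3,4\}$, then
\[
\E\sum_y\vartheta_y\,\|G_y-\kappa^{-1}\Gamma_y\|^2_{L^2(\T)}=o(ns_n).
\]
\end{proposition}

\begin{proof}
We compare an exact flow with an approximate potential, simultaneously for all
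sources. For fields $a_y$ and numbers $t_y\ge0$, we use the identity
\begin{equation}\label{e:hs}
\Big\|\sum_yt_y\,a_y\otimes a_y\Big\|_{\HS}^2
=\sum_{y,y'}t_yt_{y'}\br{a_y,a_{y'}}^2 .
\end{equation}
Recall also that the Hilbert--Schmidt norm is monotone on positive operators,
and that $(a+a')\otimes(a+a')\le2a\otimes a+2a'\otimes a'$.

\smallskip
\emph{Step 1: exact flows.} Apply \eqref{e:poinc} and Lemma \ref{l:ell} on a
cube of tame size containing $V_y$ and $B(y,1)$. By the Riesz representation
theorem, there is a field $\lambda_y$ with
\[
\br{\lambda_y,\dd f}=f_y-\int\eta(x-y)f(x)\,dx .
\]
It is supported within a tame distance of $y$, and $\|\lambda_y\|^2$ is at most
a tame multiple of $1+1/m_y$. The number of other such fields that overlap
$\lambda_y$ is tame. Moreover, the sum of $\tau_y^{-1/2}$ over a unit cube is
bounded in $L^{3/2}$. So \eqref{e:hs} and H\"older's inequality give
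\begin{equation}\label{e:local}
\E\Big\|\sum_y(m_y+\vartheta_y)\lambda_y\otimes\lambda_y\Big\|_{\HS}^2\le Cn .
\end{equation}

By \eqref{e:flux}, the field $\theta_y=[\nabla\Gamma_y]+\lambda_y$ satisfies
$\br{\theta_y,\dd f}=f_y-\bar f$. Thus $\dd G_y=P\theta_y$, where $P$ is the
orthogonal projection onto gradients. By \eqref{e:green}, \eqref{e:flux} and
Lemma \ref{l:ell}, there are tame variables $H(z)$ such that, for all $x,x'$,
\[
\big|\br{[\nabla\Gamma_x],[\nabla\Gamma_{x'}]}\big|
\le\int_\T H(z)\br{x-z}^{1-d}\br{x'-z}^{1-d}dz .
\]
The right side has $L^4$ norm at most $C\br{x-x'}^{2-d}$, even after taking a
supremum over unit cubes around $x$ and $x'$. Group the nuclei by unit cubes,
and use \eqref{e:hs} and \eqref{e:local}. This gives
\begin{equation}\label{e:T}
\E\|\mathsf T\|_{\HS}^2\le Cns_n,\qquad
\mathsf T=\sum_ym_y\,\theta_y\otimes\theta_y .
\end{equation}

\smallskip
\emph{Step 2: approximate potentials.} Fix $\eps>0$. With the objects of Lemma
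\ref{l:cell}, put
\begin{align*}
u_x&=\kappa^{-1}\Big(\Gamma_x\circ\xi
+\sum_{B,i}\partial_i\Gamma_x(x_B)\,\phi_{B,i}\Big),\\
a_x&=[\nabla\Gamma_x]+\kappa^{-1}\sum_{B,i}\partial_i\Gamma_x(x_B)\,
\sigma_{B,i}-\dd u_x .
\end{align*}
Then $\kappa a_x$ equals $\sum_{B,i}\partial_i\Gamma_x(x_B)r_{B,i}$ plus a
Taylor remainder. On an edge with $\omega_B>0$, the remainder involves
$\nabla^2\Gamma_x$ within a tame distance of $B$. Write
$\|a\|_B^2=\sum\omega_B\co\,a^2$. By \eqref{e:green}, for all $x$,
\[
\|a_x\|_B\le\eps_B|B|^{1/2}\br{x-x_B}^{1-d}+H_B\br{x-x_B}^{-d}.
\]
Here the moments of $H_B$ are bounded in terms of $\eps$, and
$\eps_B=C|B|^{-1/2}\sum_{B',i}\|r_{B',i}\|$, the sum being over the cubes $B'$
with $\omega_B\omega_{B'}\ne0$ on some edge. The probability of this overlap
decays faster than any power of $|x_B-x_{B'}|/R$, uniformly in $R$. Hence
$\|\eps_B\|_8\le C\eps$.

We now use $|\br{a_x,a_{x'}}|\le\sum_B\|a_x\|_B\|a_{x'}\|_B$ and sum the
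convolutions. The $L^4$ norm of $\br{a_x,a_{x'}}$, again with suprema over unit
cubes, is at most
\[
C\eps^2\br{x-x'}^{2-d}+C_\eps\br{x-x'}^{1-d}\log(2+|x-x'|).
\]
The last term is square-integrable on $\R^d$. As in Step 1, we obtain
\begin{equation}\label{e:E}
\E\|\mathsf A\|_{\HS}^2\le C\eps^4ns_n+C_\eps n,\qquad
\mathsf A=\sum_y\vartheta_y(a_y+\lambda_y)\otimes(a_y+\lambda_y).
\end{equation}

\smallskip
\emph{Step 3: conclusion.} Since $P\sigma_{B,i}=0$, we have
$P(a_y+\lambda_y)=\dd(G_y-u_y)$. So the value of $G_y-u_y+\bar u_y$ at $y'$ is
$\br{\theta_{y'},P(a_y+\lambda_y)}$. It follows that
\[
\sum_y\vartheta_y\|G_y-u_y+\bar u_y\|_{L^2(\T)}^2
=\operatorname{tr}(\mathsf TP\mathsf AP)
\le\|\mathsf T\|_{\HS}\|\mathsf A\|_{\HS}.
\]
By \eqref{e:T} and \eqref{e:E}, the expectation is at most
$C\eps^2ns_n+C_\eps n\sqrt{s_n}$.

Finally, $|u_x(z)-\kappa^{-1}\Gamma_x(z)|\le C_\eps H(z)\br{x-z}^{1-d}$ with
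$H(z)$ tame. The function $\br{\cdot}^{1-d}$ is square-integrable, and
$\Gamma_x$ has mean zero. So replacing $u_y-\bar u_y$ by $\kappa^{-1}\Gamma_y$
costs at most $C_\eps n$. Let $n\to\infty$, so that $s_n\to\infty$, and then
let $\eps\to0$.
\end{proof}

\section{Application to the matching cost}

\begin{theorem}\label{t:main}
Let $d\in\{3,4\}$ and $p\ge1$, and let $\kappa\in(0,\infty)$ be given by
\eqref{e:kappa}. Then
\begin{equation}\label{e:main}
\var\big(n^{p/d}M_n-\kappa^{-1}U\big)=o(\var U).
\end{equation}
Consequently, as $n\to\infty$, the following hold.
\begin{itemize}
\item[\rm(i)] If $d=3$, then
$\var M_n\sim(8\pi^4\kappa^2)^{-1}\big(\sum_{k\ne0}|k|^{-4}\big)\,
n^{(4-2p)/3}$, and
\[
n^{(p-2)/3}(M_n-\E M_n)\longrightarrow
\frac1\kappa\sum_{k\in\Z^3\setminus\{0\}}\frac{N_k^2-1}{4\pi^2|k|^2}
\quad\text{in distribution.}
\]
\item[\rm(ii)] If $d=4$, then
$\var M_n\sim(16\pi^2\kappa^2)^{-1}n^{1-p/2}\log n$, and
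\[
d_K\Big(\frac{M_n-\E M_n}{\sqrt{\var M_n}},N_0\Big)\longrightarrow0 .
\]
\end{itemize}
\end{theorem}

\begin{remarks}\leavevmode
\begin{enumerate}
\item The statistic $U$ is degenerate of order two. So \eqref{e:main} shows
that the second-order Hoeffding term of $M_n$ carries asymptotically all the
variance.
\item The limit in (i) has a positive third cumulant, and is not Gaussian.
\item The statistic $U$ does not depend on $p$. Hence the optimal costs for two
different exponents, computed from the same points, have correlation tending to
one.
\item For $p=2$ one has $[\be_i]_{yy'}=2(y_i'-y_i)$, so $\kappa=1/2$. This is
the value predicted by the linearisation of \cite{CLPS}. We have no closed
formula for other exponents.
\item The homogenisation is qualitative, so we obtain no rate of convergence
for $M_n$. The proof uses both translation invariance and the randomness of the
two samples. It does not cover the cube, or the matching of one sample with
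Lebesgue measure.
\end{enumerate}
\end{remarks}

The proof has two parts. We first linearise $\Psi$ in the masses, and then
express the masses through the two samples.

\begin{lemma}\label{l:lin}
For $d\in\{3,4\}$ and $x\in\T$, one has
$\E\big(\Psi(x)+\kappa^{-1}\sum_bm_b\Gamma(x-Y_b)\big)^2=o(s_n)$.
\end{lemma}

\begin{proof}
In the representation of Proposition \ref{p:dir}, let
\[
\Phi(x)=\frac\Sigma n\,\Psi(x)+\kappa^{-1}\sum_b\tau_b\Gamma(x-Y_b).
\]
This is $\Sigma/n$ times the variable in the statement. Since $\Sigma$ is
independent of $\beta$ and $\E\Sigma^2\ge n^2$, it suffices to bound
$\E\Phi(x)^2$. The function $\Phi$ is stationary with spatial mean zero, so it
is centred.

We have $\partial_{\tau_b}m_{b'}=(n/\Sigma)(\delta_{bb'}-m_{b'}/n)$. Hence
\eqref{e:der} gives
\[
\partial_{\tau_b}\Phi=\Psi/n-G_{Y_b}+\kappa^{-1}\Gamma_{Y_b}.
\]
Apply Lemma \ref{l:hardy} with $a=3/4$, and average over $x$. The term $\Psi/n$
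contributes $O(L^2/n)$, by Proposition \ref{p:loc}(ii). The remaining terms
contribute $o(s_n)$, by Proposition \ref{p:green}.
\end{proof}

We now return to the original probability space, where $m$ is a function of
$X_1,\dots,X_{n-1}$ and $Y$.

\begin{lemma}\label{l:exch}
For every smooth $\zeta$ with mean zero on $\T$,
\[
\E\Big(\sum_b(m_b-1)\zeta(Y_b)+\sum_{i<n}\zeta(X_i)\Big)^2
\le C\int_\T|\nabla\zeta|^2 .
\]
\end{lemma}

\begin{proof}
Call the two sums $I$ and $J$. Clearly $\E J^2\le\int\zeta^2$. By Proposition
\ref{p:dir}, given $Y$ the masses have mean one and covariances
$\frac n{n+1}(\delta_{bb'}-\frac1n)$. Thus $\E I^2\le\int\zeta^2$.

The points $X_i$ are exchangeable, so
\[
n\,\E\Big[\zeta(Y_{\pi(n)})\sum_{i\le n}\zeta(X_i)\Big]
=\E\Big[\sum_b\zeta(Y_b)\sum_{i\le n}\zeta(X_i)\Big]=0 .
\]
Given $X_1,\dots,X_{n-1}$ and $Y$, the event $\{\pi(n)=b\}$ has probability
$m_b/n$. Therefore
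\[
\E[IJ]=n\,\E[\zeta(Y_{\pi(n)})J]=-n\,\E[\zeta(Y_{\pi(n)})\zeta(X_n)].
\]
Both $X_n$ and $Y_{\pi(n)}$ are uniform, and so
\[
\E(I+J)^2\le n\,\E\big(\zeta(Y_{\pi(n)})-\zeta(X_n)\big)^2 .
\]
By translation invariance, $Y_{\pi(n)}-X_n$ is independent of $X_n$. The right
side is thus at most $\E|Y_{\pi(n)}-X_n|^2\int|\nabla\zeta|^2$, and Corollary
\ref{c:edges} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By \eqref{e:green}, $\int|\nabla\Gamma|^2\le C$. Also
\[
D_nU=\sum_{i<n}\Gamma(X_n-X_i)-\sum_b\Gamma(X_n-Y_b).
\]
Combine \eqref{e:DF}, Lemma \ref{l:lin}, and Lemma \ref{l:exch} with
$\zeta=\Gamma_x$, integrating over the value $x$ of $X_n$. We obtain
\[
\E\big(D_n(F-\kappa^{-1}U)\big)^2=o(s_n).
\]
Both $F$ and $U$ are invariant under permutations within a sample and under the
exchange of the two samples. So the same estimate holds for all $2n$
coordinates, and \eqref{e:ES} gives $\var(F-\kappa^{-1}U)=o(ns_n)$.

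By Proposition \ref{p:U}, $\var U$ has order $ns_n$, which proves
\eqref{e:main}. Statements (i) and (ii) follow from the same proposition.
\end{proof}

\end{document}
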